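\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=24mm]{geometry}
\usepackage{titlesec,enumitem}
\usepackage[hidelinks]{hyperref}
\titleformat{\section}{\centering\normalfont\scshape}{\thesection.}{.6em}{}
\setlist[enumerate]{leftmargin=2em,itemsep=2pt,topsep=4pt,label=\textup{(\roman*)}}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\PP}{\mathbf P}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\jj}{\mathfrak j}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Def}{Def}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{lettertheorem}{Theorem}
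\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large\bfseries Nonreduced and superabundant Severi varieties\\ on surfaces in $\PP^3$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Severi varieties of irreducible nodal curves on an arbitrary
smooth surface $X\subset\PP^3$ of degree $d$. For a curve cut on $X$ by a
surface with ordinary singularities, we give a cohomological criterion
under which the local equations of the Severi variety are the squares of
the equations of the equisingular deformation space of that surface. For
$d\ge6$ this produces generically nonreduced components of unbounded
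multiplicity. For $d\ge12$ it shows that the Severi varieties of the single
surface $X$ satisfy Murphy's law up to nilpotents. If the surface is allowed
to range over all regular surfaces, every singularity occurs exactly.
Finally, for $d\ge6$ we construct superabundant components whose general
curve is not cut on $X$ by any surface singular in codimension one. This
answers a question of Chiantini and Ciliberto in the negative.
\end{abstract}

\section{Introduction}
Let $X$ be a smooth complex projective surface and $L$ a line bundle on
$X$. The irreducible curves in $|L|$ with $\delta$ nodes and no other
singularities form a locally closed subscheme
\[
V_{L,\delta}(X)\subset|L|,
\]
the \emph{Severi variety}. Each node contributes one local equation, so the
expected dimension is $\max\{\dim|L|-\delta,-1\}$. A component of larger
dimension is called \emph{superabundant}. When $X\subset\PP^3$ and
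$L=\OO_X(n)$ we write $V_{n,\delta}(X)$. The classical problem of the
completeness of the characteristic series asks whether these schemes are
smooth, and the dimension problem asks where superabundant components come
from.

We show that both problems have pathological answers on every smooth
surface of degree at least six in $\PP^3$, however general. Its Severi
varieties have components that are singular at every point, and from degree
twelve on their reduced singularities are arbitrary. They also have
superabundant components of a kind that Chiantini and Ciliberto asked
whether one could exclude.

Severi \cite{Severi} proved that $V_{L,\delta}(\PP^2)$ is smooth of the
expected dimension. The same holds on del Pezzo and K3 surfaces
\cite{Tan1,Tan2}, hence on all smooth surfaces of degree $d\le4$ in
$\PP^3$. On surfaces of general type, Chiantini and Sernesi \cite{CS} and
Flamini \cite{Flamini} use Bogomolov instability to prove smoothness when
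$\delta$ is small. Chiantini and Sernesi also find singular points on Severi
varieties of a general quintic, by cutting it with projections of surfaces
in $\PP^4$; the components in their examples are generically smooth
\cite[\S4]{CS}. Chiantini and Ciliberto \cite{CC} construct reduced
components of the expected dimension on a general surface, and superabundant
ones for $d\ge8$ by cutting with cones over nodal plane curves. They ask
whether, on a general surface in $\PP^3$, the general curve of every
superabundant component is cut out by a surface singular in codimension one
\cite[Introduction]{CC}. We take from \cite{CS,CC} the idea of producing
nodal curves from nonnormal surfaces.

For plane curves with nodes and cusps, obstructed examples were found by
Wahl \cite{Wahl}. Vakil \cite{Vakil} proved that the families of such curves
satisfy \emph{Murphy's law}: every singularity of finite type over $\Z$
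occurs on them, up to smooth factors. The cusps are essential there, by
Severi's theorem. We are not aware of an earlier generically nonreduced
component, or of a universality theorem, for Severi varieties of purely
nodal curves on a general surface in $\PP^3$.

We address three questions. Can a Severi variety of a general surface be
nonreduced along a whole component? Which singularities occur on Severi
varieties? Do nonnormal surfaces cut out all superabundant families?
Theorems~\ref{thm:A}--\ref{thm:C} treat them in this order.

The first question is answered by sections of rational scrolls.

\begin{lettertheorem}\label{thm:A}
Let $X\subset\PP^3$ be a smooth surface of degree $d\ge6$. Let $n\ge3$ and
$\delta=d\binom{n-1}2$. There is a curve $C\in V=V_{n,\delta}(X)$ with
\[
\widehat\OO_{V,C}\simeq
\C[[\lambda_1,\dots,\lambda_{4n+1}]][\varepsilon_1,\dots,\varepsilon_{2n-4}]
/(\varepsilon_1^2,\dots,\varepsilon_{2n-4}^2).
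\]
In particular, $V$ has a generically nonreduced component of dimension
$4n+1$ and multiplicity $4^{n-2}$.
\end{lettertheorem}

Theorem~\ref{thm:A} is proved in Section~\ref{sec:scrolls}. There is one
nilpotent $\varepsilon_i$ for each pinch point of the scroll, although the
curve does not pass through these points. This is reminiscent of the local
contributions of Burns and Wahl \cite{BW} to deformations of surfaces. The
general statement behind it is Theorem~\ref{thm:comparison}.

For the second question, say that two complete local $\C$-algebras have the
same \emph{type} if they become isomorphic after finitely many power series
variables are adjoined to each.

\begin{lettertheorem}\label{thm:B}\leavevmode
\begin{enumerate}
\item Let $X\subset\PP^3$ be a smooth surface of degree $d\ge12$. For every
scheme $Z$ of finite type over $\Z$ and every $o\in Z(\C)$, there are a
curve $C$ in some $V=V_{n,\delta}(X)$, a power series ring $\Lambda$ over
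$\C$, and elements $g_1,\dots,g_r\in\Lambda$ such that
\[
\widehat\OO_{V,C}\simeq\Lambda/(g_1^2,\dots,g_r^2)
\]
and $\Lambda/(g_1,\dots,g_r)$ has the type of $\widehat\OO_{Z_\C,o}$.
\item For every scheme $Z$ of finite type over $\C$ and every
$o\in Z(\C)$, there are a smooth projective surface $S'$ with
$H^1(\OO_{S'})=0$ and a curve $C$ in some $V=V_{L',\delta}(S')$ such that
$\widehat\OO_{V,C}\simeq\widehat\OO_{Z,o}$.
\end{enumerate}
\end{lettertheorem}

The two parts are Propositions~\ref{prop:fixed} and~\ref{prop:varying}.
Part (i) rests on Vakil's theorem for deformations of surfaces. It implies
that every reduced singularity type defined over $\Z$ appears on the reduced
Severi varieties of one given surface.

The curves in Theorems~\ref{thm:A} and~\ref{thm:B}(i) are cut by nonnormal
surfaces. For the third question we use scrolls that contain a plane section
of $X$, and we keep only the residual intersection.

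\begin{lettertheorem}\label{thm:C}
Let $X\subset\PP^3$ be a smooth surface of degree $d\ge6$. For every
sufficiently large $n$, some $V_{n,\delta}(X)$ has a superabundant component
$W$ with the following property: every surface of degree $n$ that cuts a
general member of $W$ on $X$ has only isolated singularities.
\end{lettertheorem}

Thus the question of Chiantini and Ciliberto has a negative answer in every
degree $d\ge6$. Theorem~\ref{thm:C} follows from
Lemmas~\ref{lem:residual}--\ref{lem:subset}.

Our arguments do not cover quintics (Remark~\ref{rem:quintic}), and we do
not claim that the bound $12$ is optimal. We also leave open whether the
squares in Theorem~\ref{thm:B}(i) can be removed while $X$ stays fixed.

Section~\ref{sec:setup} recalls locally trivial deformations and ordinary
singularities. Section~\ref{sec:pinch} computes the obstruction attached to
a pinch point and deduces the local equations of the Severi variety.
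Sections~\ref{sec:scrolls} and~\ref{sec:murphy} prove
Theorems~\ref{thm:A} and~\ref{thm:B}. Section~\ref{sec:residual}, which does
not depend on Sections~\ref{sec:pinch}--\ref{sec:murphy}, constructs the
residual curves and proves Theorem~\ref{thm:C}.

\section{Notation and preliminaries}\label{sec:setup}
We work over $\C$. Throughout, $X\subset\PP^3$ is a smooth surface of degree
$d\ge5$ with equation $f$, and $k=d-4$, so that $\omega_X=\OO_X(k)$. Local
arguments use the analytic topology. On projective varieties we identify
algebraic and analytic coherent cohomology. The letter $A$ denotes an
Artinian local $\C$-algebra with residue field $\C$ and maximal ideal
$\mm_A$. A \emph{small extension} is a surjection $A'\to A$ whose kernel $J$
satisfies $\mm_{A'}J=0$.

Let $D$ be a reduced divisor in a complex manifold $Q$. A deformation
$D_A\subset Q\times\Spec A$ is \emph{locally trivial} if, locally on $Q$, it
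is the image of $D\times\Spec A$ under an $A$-automorphism that reduces to
the identity. Let $N'_D\subset\OO_D(D)$ be the image of $T_Q$. We need the
following standard facts; compare \cite[\S4.7]{Sernesi}.

\begin{lemma}\label{lem:torsor}
Let $D_A$ be locally trivial, and let $A'\to A$ be a small extension with
kernel $J$. The sheaf of locally trivial lifts of $D_A$ to $A'$ is a torsor
under $N'_D\otimes J$. Its class in $H^1(N'_D)\otimes J$ is therefore the
obstruction to a global lift. If $D$ has normal crossings and
$\nu:\widetilde D\to Q$ is its normalization, then
$N'_D=\nu_*(\omega_{\widetilde D}\otimes\nu^*\omega_Q^{-1})$.
\end{lemma}
\begin{proof}
Locally we may assume that $D_A$ has the constant equation $F$. Its lifts
have equations $F+G$ with $G\in\OO_Q\otimes J$. Such a lift is trivial if
$G\in(F,\partial F)\otimes J$. Conversely, let $\phi$ trivialize it. Modulo
$J$, the automorphism $\phi$ is the exponential of a vector field tangent to
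$D$ with coefficients in $\mm_A$. Lifting this field, we may assume
$\phi\equiv\mathrm{id}\pmod J$, and then $G\in(F,\partial F)\otimes J$.

For normal crossings, $N'_D$ is locally the direct sum of the normal bundles
of the branches. Adjunction gives the last formula.
\end{proof}

Near a node, any deformation of a curve has the form $uv=c$ with $c$ a
function on the base. These functions $c$ generate the ideal of the Severi
variety \cite{Wahl}, \cite[\S1]{CS}. Since $H^1(\OO_X)=0$, for
$C\in V=V_{n,\delta}(X)$ the ring $\widehat\OO_{V,C}$ pro-represents the
functor $\VV$ of locally trivial deformations of $C$ in $X$.

\begin{definition}\label{def:ordinary}
Let $Y$ be a smooth connected projective surface. A finite morphism
$\nu:Y\to\PP^3$, birational onto its image $T$, is \emph{ordinary} if $T$
has normal crossings except at finitely many \emph{pinch points}. At each of
these there are coordinates in which
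\begin{equation}\label{eq:pinch}
T=\{y^2=x^2z\},\qquad \nu(x,u)=(x,\,xu,\,u^2).
\end{equation}
We write $P\subset Y$ for the set of points lying over the pinch points,
and put
\[
Y^\circ=Y\setminus P,\qquad H=\nu^*\OO(1),\qquad M=K_Y+4H.
\]
We call $\nu$ \emph{transverse to $X$} if $X$ avoids the pinch points and
triple points and is transverse to the smooth locus and the double curve of
$T$.
\end{definition}

A general projection to $\PP^3$ of a smooth projective surface is ordinary
\cite{Mather}, \cite[Chapter~4, \S6]{GH}. By Kleiman's theorem
\cite{Kleiman} it becomes transverse to $X$ after a general projective
transformation. In that case $\widetilde C=\nu^{-1}(X)\in|dH|$ is smooth. It
is connected because $H$ is ample. So $C=T\cap X$ is an irreducible nodal
curve with normalization $\widetilde C$, and its nodes are the points where
$X$ meets the double curve.

Let $\Def(\nu)$ be the functor of deformations of the pair $(Y,\nu)$ with
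fixed target. Its relation with $T$ is classical \cite{Kodaira,Horikawa}.

\begin{lemma}\label{lem:defnu}
If $\nu$ is ordinary, then $\Def(\nu)$ is isomorphic to the functor of
locally trivial deformations of $T$ in $\PP^3$.
\end{lemma}
\begin{proof}
Locally over $\PP^3$, every section of $\nu^*T_{\PP^3}$ is the sum of a
vector field on $Y$ and a vector field on $\PP^3$. This is clear at normal
crossings. At a pinch point $\OO_Y=\OO_T+\OO_Tu$, and it suffices to note
that $\partial_x,\partial_u,u\partial_x$ map to $(1,u,0)$, $(0,x,2u)$ and
$(u,z,0)$. By induction on the length of $A$, every deformation $\nu_A$ is
locally obtained from the constant one by an $A$-automorphism of the target.
The zeroth Fitting ideal of $\nu_{A*}\OO$ thus defines a locally trivial
deformation of $T$.

Conversely, the transition automorphisms of a locally trivial deformation
are exponentials of nilpotent vector fields tangent to $T$. Such fields lift
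uniquely to $Y^\circ$, and extend across $P$ by Hartogs' theorem. Gluing by
the lifted automorphisms gives the inverse construction.
\end{proof}

\section{Pinch points and local equations}\label{sec:pinch}
In this section $\nu:Y\to\PP^3$ is ordinary and transverse to $X$, its image
$T$ has degree $n$, and $C=T\cap X$. We compare $\VV$ with the functor
\[
\TT(A)=\{\text{deformations $T_A\subset\PP^3_A$ of $T$ that are locally
trivial on $\PP^3\setminus\nu(P)$}\}.
\]
We first describe such a deformation near a pinch point, and then determine
when it lifts. The outcome is Theorem~\ref{thm:comparison}.

\begin{lemma}\label{lem:normalform}
Let $F\in A\otimes\C\{x,y,z\}$ reduce to $y^2-x^2z$ modulo $\mm_A$.
\begin{enumerate}
\item After a coordinate change over $A$ that reduces to the identity,
\[
F=y^2-x^2z-ax-b(z),\qquad a\in\mm_A,\quad b\in\mm_A\otimes\C\{z\}.
\]
Such a normal form over a quotient of $A$ lifts to one over $A$.
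\item The deformation $\{F=0\}$ is locally trivial away from the origin if
and only if $b=0$ and $a^2=0$.
\item It is locally trivial at the origin if and only if $b=0$ and $a=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Jacobian ideal of $y^2-x^2z$ is $\jj_0=(y,xz,x^2)$, and
$\C x\oplus\C\{z\}$ is a complement to it. Induction along small extensions
gives (i).

Put $\jj=(F,F_x,F_y,F_z)$. At a point where the deformation is locally
trivial, $\OO/\jj$ is flat over $A$, so $\jj\cap\mm_A^i\OO=\mm_A^i\jj$ for
all $i$. Consequently the $\mm_A$-adic leading term of any element of $\jj$
has its coefficients in $\jj_0$.

Where $z\ne0$ we can write
\begin{equation}\label{eq:square}
F=y^2-z\Bigl(x+\frac a{2z}\Bigr)^2-c(z),\qquad c=b-\frac{a^2}{4z}.
\end{equation}
If $c=0$, the deformation is locally trivial there. Conversely, at a point
$(0,0,z_0)$ with $z_0\ne0$ we have $c\in\jj$, whereas $\jj_0=(x,y)$ contains
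no nonzero function of $z$. So local triviality forces $c=0$. The identity
$4zb=a^2$ is equivalent to $b=0$ and $a^2=0$. The central fibre is smooth
off the $z$-axis, so (ii) follows.

For (iii) we may assume $b=0$. Then $ax=2zF_z-xF_x\in\jj$, while
$x\notin\jj_0$ at the origin. Local triviality therefore forces $a=0$. The
converse is clear.
\end{proof}

Thus every $T_A\in\TT(A)$ has, for each $p\in P$, a local equation
$y^2-x^2z-a_px$ with $a_p^2=0$. The following functionals decide whether the
curve $C$ detects these relations.

\begin{definition}\label{def:separate}
For $p\in P$, choose a nonzero vector $\partial_u$ in the kernel of $d\nu_p$
and a generator $s$ of $\OO_{\PP^3}(k)$ near $\nu(p)$. Define
\[
\partial_p:H^0(Y,kH)\longrightarrow\C,\qquad
\partial_pG=\partial_u(G/\nu^*s).
\]
We say that $kH$ \emph{separates the pinch points} if the functionals
$\partial_p$, $p\in P$, are linearly independent.
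\end{definition}

The vector $\partial_u$ kills every function pulled back from $\PP^3$. Hence
other choices only multiply $\partial_p$ by a nonzero constant.

\begin{proposition}\label{prop:lifting}
Assume that $kH$ separates the pinch points. Let $T_A\in\TT(A)$, let
$A'\to A$ be a small extension with kernel $J$, and let $a'_p\in A'$ lift
$a_p$. Then $C_A=T_A\cap X_A$ belongs to $\VV(A)$, and the following are
equivalent:
\begin{enumerate}
\item $T_A$ lifts to $\TT(A')$;
\item $C_A$ lifts to $\VV(A')$;
\item $(a'_p)^2=0$ for every $p\in P$.
\end{enumerate}
When they hold, the lifts of $T_A$ form a torsor under $H^0(Y,M)\otimes J$.
\end{proposition}
\begin{proof}
Near a point of $X$, the surface $T_A$ is a union of at most two smooth
branches, and transversality gives $C_A\in\VV(A)$. The same remark over $A'$
proves (i)$\Rightarrow$(ii).

The surface $T$ is Cohen--Macaulay, so sections of $\OO_T(n)$ extend across
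$\nu(P)$. Hence every analytic lift of $T_A$ over $\PP^3\setminus\nu(P)$
extends uniquely to a hypersurface in $\PP^3_{A'}$. By
Lemma~\ref{lem:torsor}, the obstruction to (i) is a class
\[
\theta\in H^1(Y^\circ,M)\otimes J.
\]
If it vanishes, the lifts form a torsor under
$H^0(Y^\circ,M)\otimes J=H^0(Y,M)\otimes J$. By adjunction,
$\omega_{\widetilde C}\otimes\nu^*\omega_X^{-1}=M|_{\widetilde C}$.
Intersecting local lifts with $X$ shows that the obstruction to (ii) is
$\theta|_{\widetilde C}$.

We compute the restriction $\theta_p$ of $\theta$ to a punctured bidisc
around $p\in P$, using the cover by $\{x\ne0\}$ and $\{u\ne0\}$. Where
$x\ne0$ the surface is smooth, and we take the lift $F'=y^2-x^2z-a'_px$.
Where $z\ne0$ we take $F'-(a'_p)^2/4z$. This is a lift because
$(a'_p)^2\in J$, and it is locally trivial by \eqref{eq:square}.

The identification of $N'_T$ with $\nu_*M$ is given by the Poincar\'e
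residue of $dx\wedge dy\wedge dz/(y^2-x^2z)$. Up to sign, this residue is
$dx\wedge dz/2y=dx\wedge du/x$. Since $z=u^2$, we obtain
\begin{equation}\label{eq:localclass}
\theta_p=\pm\frac14\Bigl[\frac{dx\wedge du}{xu^2}\otimes e\Bigr]
\otimes(a'_p)^2,
\qquad e=\nu^*(\partial_x\wedge\partial_y\wedge\partial_z).
\end{equation}
Kodaira vanishing gives $H^1(Y,M)=0$. By the Mayer--Vietoris sequence,
$\theta$ vanishes as soon as all $\theta_p$ do. This proves
(iii)$\Rightarrow$(i).

Finally assume (ii). On $Y^\circ$ we have the exact sequence
\begin{equation}\label{eq:restriction}
0\longrightarrow\omega_Y(-kH)\xrightarrow{\ f\ }\OO_Y(M)
\longrightarrow\OO_{\widetilde C}(M)\longrightarrow0 .
\end{equation}
Since $\theta|_{\widetilde C}=0$, we can write $\theta=f\theta'$. For
$G\in H^0(Y,kH)$, the product $G\theta'$ lies in
$H^1(Y^\circ,\omega_Y)\otimes J$. Its residues at the points of $P$ add up
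to zero, by Stokes' theorem applied to a Dolbeault representative
\cite[Chapter~5, \S1]{GH}.

The surface $X$ avoids $\nu(p)$, so $f/e$ is the pullback of a local
generator of $\OO_{\PP^3}(k)$. Use this generator to normalize $\partial_p$.
By \eqref{eq:localclass}, the residue of $G\theta'$ at $p$ is
$\pm\frac14(a'_p)^2\partial_pG$. Therefore
\[
\sum_{p\in P}\pm(a'_p)^2\,\partial_pG=0\qquad\text{for all }G\in H^0(Y,kH).
\]
The independence of the $\partial_p$ gives (iii).
\end{proof}

The lifting criterion determines the complete local ring of the Severi
variety once the tangent spaces of $\TT$ and $\VV$ agree.

\begin{theorem}\label{thm:comparison}
Let $\nu:Y\to\PP^3$ be ordinary and transverse to $X$, and let $V$ be the
Severi variety containing $C=T\cap X$. Assume that
$H^1(Y,kH)=H^2(Y,kH)=0$ and that $kH$ separates the pinch points. Let
$\Lambda$ be a power series ring in $h^0(Y,M)$ variables. Then there are
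elements $g_p$, $p\in P$, of its maximal ideal such that
\[
\widehat\OO_{V,C}\simeq\Lambda/(g_p^2:p\in P)
\]
and $\Lambda/(g_p:p\in P)$ pro-represents $\Def(\nu)$.
\end{theorem}
\begin{proof}
By Serre duality and \eqref{eq:restriction}, now taken on $Y$, restriction
is an isomorphism $H^0(Y,M)\simeq H^0(\widetilde C,M)$. Together with
Proposition~\ref{prop:lifting}, this shows that along any small extension
the lifts of $T_A$ correspond bijectively to those of $C_A$. By induction on
length, $\TT\to\VV$ is an isomorphism.

Write $\widehat\OO_{V,C}=\Lambda/I$ with $I\subset\nn^2$, where $\nn$ is the
maximal ideal of $\Lambda$. Apply Lemma~\ref{lem:normalform}(i) successively
to the truncations of the universal element of $\TT$. This gives compatible
normal forms, hence elements $a_p\in\Lambda/I$ with $a_p^2=0$. Lift them to
$g_p\in\nn$, and put $I_0=(g_p^2:p\in P)\subset I$.

For $j\ge1$ consider the small extension
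\[
A'=\Lambda/(\nn I+I_0+\nn^j)\longrightarrow A=\Lambda/(I+\nn^j).
\]
It satisfies condition (iii) of Proposition~\ref{prop:lifting}. So the map
$\Lambda/I\to A$ lifts to $A'$, giving a homomorphism $\phi:\Lambda\to A'$
with $\phi(I)=0$. On $\nn$, it differs from the quotient map by elements
killed by $\mm_{A'}$. The two maps therefore agree on $\nn^2\supset I$.
Hence $I\subset\nn I+I_0+\nn^j$ for all $j$, and $I=I_0$ by Krull's theorem
and Nakayama's lemma.

By Lemma~\ref{lem:normalform}(iii), the ring $\Lambda/(g_p:p\in P)$
pro-represents the deformations of $T$ that are locally trivial everywhere.
Lemma~\ref{lem:defnu} identifies these with $\Def(\nu)$.
\end{proof}

\section{Rational scrolls and nonreduced components}\label{sec:scrolls}
Let $n\ge3$, and let $Y=\PP(\OO(1)\oplus\OO(n-1))\subset\PP^{n+1}$ be the
rational normal scroll of degree $n$, with hyperplane class $H$. We verify
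the hypothesis on pinch points by specializing the projection.

\begin{lemma}\label{lem:scroll}
For a general projection $\nu:Y\to\PP^3$ and $k\ge2$, there are $2n-4$ pinch
points, and $kH$ separates them.
\end{lemma}
\begin{proof}
Let $\alpha,\beta$ be the fibre coordinates of $Y$. The sections of $H$ are
the expressions $\alpha h_1+\beta h_{n-1}$, where $h_i$ is a form of degree
$i$ in $w_0,w_1$. Choose general forms $\phi,\psi$ of degree $n-1$, and
consider the morphism
\[
\nu_0=(\alpha w_0:\alpha w_1:\beta\phi:\beta\psi).
\]

The Wronskian defines a morphism from the Grassmannian of pencils of forms
of degree $n-1$ to $\PP^{2n-4}$. It is linear in the Pl\"ucker coordinates,
hence finite. Both spaces have dimension $2n-4$, so it is surjective.
Therefore the Wronskian $\mathrm{Wr}(\phi,\psi)$ has $2n-4$ simple zeros,
and the differential of $\mathrm{Wr}$ at $(\phi,\psi)$ maps onto the forms
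of degree $2n-4$.

The map $\nu_0$ is an immersion where $\alpha\ne0$. Near $\alpha=0$, after
changing bases and rescaling $\alpha$, it is
\[
(\alpha,w)\longmapsto(\alpha,\,\alpha w,\,r(w)),\qquad r=\phi/\psi .
\]
Its ramification scheme is $\{\alpha=r'(w)=0\}$. This consists of $2n-4$
reduced points $p$, and at each of them the kernel of $d\nu_0$ is spanned by
$\partial_w$.

Let $\dot\phi,\dot\psi$ be forms of degree $n-1$, and let
$\dot r=(\psi\dot\phi-\phi\dot\psi)/\psi^2$ be the corresponding first-order
variation of $r$. For $G=\beta^2(\psi\dot\phi-\phi\dot\psi)\in H^0(2H)$, the
local generator $(\beta\psi)^2$ gives $\partial_pG=\dot r'(p)$. Since
$\mathrm{Wr}=\psi^2r'$, this is a fixed nonzero multiple of the value at $p$
of the variation of $\mathrm{Wr}$. These $2n-4$ values can be prescribed
arbitrarily. So the $\partial_p$ are independent on $H^0(2H)$. Multiplying
$G$ by a power of a general linear form on $\PP^3$ gives independence for
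all $k\ge2$.

The ramification scheme is determinantal, and for $\nu_0$ it is reduced of
the expected codimension two. It is therefore finite \'etale over a
neighbourhood of $\nu_0$ in the space of projections, and the kernel
directions vary continuously. Both assertions persist for a general
projection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take a general projection $\nu$, which is ordinary and transverse to $X$. A
general plane section of $T$ is a rational nodal curve of degree $n$. So the
double curve has degree $\binom{n-1}2$, and $C=T\cap X$ has
$d\binom{n-1}2$ nodes. We have $k\ge2$ and $H^i(Y,kH)=0$ for $i>0$. By
Lemma~\ref{lem:scroll}, Theorem~\ref{thm:comparison} applies. Since
$K_Y\cdot H=-n-2$, the ring $\Lambda$ has dimension
\[
h^0(Y,M)=1+2(K_Y+4H)\cdot H=6n-3 .
\]

The tangent and obstruction spaces of $\Def(\nu)$ are $H^0$ and $H^1$ of
$N_\nu=\nu^*T_{\PP^3}/T_Y$ \cite{Horikawa}, \cite[\S3.4]{Sernesi}. The Euler
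sequence gives $H^i(\nu^*T_{\PP^3})=0$ for $i>0$. On a Hirzebruch surface,
$H^2(T_Y)=0$ and $\chi(T_Y)=6$. Thus $N_\nu$ has no higher cohomology, and
$\Def(\nu)$ is smooth of dimension
\[
4(n+2)-1-6=4n+1=(6n-3)-(2n-4).
\]
The $2n-4$ elements $g_p$ are therefore part of a regular system of
parameters of $\Lambda$. This gives the stated local ring, whose
multiplicity is $2^{2n-4}$.
\end{proof}

\begin{example}
Let $d=6$ and $n=3$. Then $T$ is a cubic with a double line, and $C$ has six
collinear nodes. These impose only four conditions on cubics, so the tangent
space of $V_{3,6}(X)$ at $C$ has dimension $15$. The component through $C$
has the expected dimension $19-6=13$ and multiplicity four.
\end{example}

\begin{remark}\label{rem:quintic}
For $d=5$ the functionals $\partial_p$ act on $H^0(Y,H)$ and kill the four
coordinates. Their span has dimension at most $n-2<2n-4$, so the hypothesis
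of Theorem~\ref{thm:comparison} fails. The dimension estimate of
Lemma~\ref{lem:dimension} also fails for $d=5$.
\end{remark}

\section{Severi varieties with prescribed singularities}\label{sec:murphy}
\subsection{A fixed surface of degree at least twelve}
We apply Theorem~\ref{thm:comparison} to pluricanonical projections. Here
the pinch points are separated by a vanishing argument.

\begin{lemma}\label{lem:canonical}
Let $Y$ be a smooth projective surface with $K_Y$ ample, and let $k\ge8$.
For $m\gg0$ and every ordinary $\nu:Y\to\PP^3$ with $H=mK_Y$, the class $kH$
separates the pinch points.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the bundle of first-order principal parts of $\OO_Y(H)$.
It is an extension of $\OO_Y(H)$ by $\Omega_Y(H)$, and its determinant is
$K_Y+3H$. The coordinates of $\nu$ define a map $\OO_Y^4\to\mathcal P$. By
\eqref{eq:pinch}, its maximal minors generate the ideal $\II_P$ of the
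reduced set $P$. The Hilbert--Burch theorem gives an exact sequence
\[
0\longrightarrow\mathcal P^\vee\longrightarrow\OO_Y^4
\longrightarrow\II_P(K_Y+3H)\longrightarrow0 .
\]
In particular $\II_P(K_Y+3H)$ is globally generated. A general section $G_0$
of it has nonzero derivative along $\ker d\nu_p$ for every $p\in P$.

Twist the sequence by $D=(k-6)H-2K_Y$. Both $D$ and $D-H=((k-7)m-2)K_Y$ are
large multiples of $K_Y$. Serre vanishing gives
\[
H^1(\OO_Y(D))=H^2(\OO_Y(D-H))=H^2(T_Y(D-H))=0 .
\]
It follows that $H^2(\mathcal P^\vee(D))=0$ and
$H^1(\II_P((k-3)H-K_Y))=0$. Sections $G_1$ of $(k-3)H-K_Y$ thus take
arbitrary values on $P$. Since $G_0$ vanishes on $P$, the number
$\partial_p(G_0G_1)$ is a fixed nonzero multiple of $G_1(p)$. Hence the
$\partial_p$ are independent.
\end{proof}

\begin{proposition}\label{prop:fixed}
Theorem~\ref{thm:B}\textup{(i)} holds.
\end{proposition}
\begin{proof}
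By \cite[Theorem~1.1 and \S4]{Vakil}, there is a smooth projective surface
$Y$ with $K_Y$ very ample and $H^1(\OO_Y)=0$ whose versal deformation ring
has the type of $\widehat\OO_{Z_\C,o}$. Take $m\gg0$, and let $\nu$ be a
general projection of the $m$-canonical embedding of $Y$. It is ordinary and
transverse to $X$, and $H^i(Y,kH)=0$ for $i>0$. Since $k=d-4\ge8$,
Lemma~\ref{lem:canonical} allows us to apply Theorem~\ref{thm:comparison}.

It remains to check that $\Def(\nu)\to\Def(Y)$ is smooth. Let $(Y_A,\nu_A)$
be a deformation of $\nu$, and let $Y_{A'}$ be a lift of $Y_A$. Since
$H^1(\OO_Y)=0$, we have $\nu_A^*\OO(1)\simeq\omega_{Y_A/A}^{\otimes m}$.
This bundle extends to $Y_{A'}$. The four sections defining $\nu_A$ extend
because $H^1(Y,mK_Y)=0$. Thus $\nu_A$ lifts.
\end{proof}

\subsection{Varying the surface}
On a double cover, a simple tangency with the branch curve gives a node. Its
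local equation depends only on the restriction of the linear system to the
branch curve, and we can choose that restriction freely.

\begin{proposition}\label{prop:varying}
Theorem~\ref{thm:B}\textup{(ii)} holds.
\end{proposition}
\begin{proof}
Embed a neighbourhood of $o$ in an affine space, with $o$ at the origin. We
repeatedly adjoin a new variable equal to the square of a linear form. By
the identity $4ab=(a+b)^2-(a-b)^2$, finitely many such steps make the
original equations linear. We may therefore assume that $Z$ is defined in
$\mathbf A^N$, with coordinates $\lambda=(\lambda_1,\dots,\lambda_N)$, by
equations
\[
\ell_i(\lambda)-m_i(\lambda)^2=0\qquad(1\le i\le\delta),
\]
where $\ell_i\ne0$ and $m_i$ are linear forms and $N,\delta\ge1$.

For each $i$, the binary quadrics
\[
\lambda_0w_1^2+2m_i(\lambda)w_0w_1+\ell_i(\lambda)w_0^2
\]
have no common zero as $(\lambda_0,\lambda)$ varies. They define a morphism
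$\PP^1\to\PP^N$, where $(\lambda_0,\lambda)$ are coordinates on
$H^0(\PP^N,\OO(1))$. Pairing these morphisms with disjoint lines in $\PP^3$,
we obtain disjoint smooth curves $\Gamma_i\subset\PP^N\times\PP^3$. Let
$\Gamma$ be their union.

Let $S$ be the intersection of $N+1$ general divisors of bidegree $(e,e)$
containing $\Gamma$, where $e\gg0$. It is smooth off $\Gamma$ by Bertini's
theorem. It is smooth along $\Gamma$ because $N+1$ general sections of the
twisted conormal bundle, which has rank $N+2$, are everywhere independent on
a curve. Put $L=\OO_S(1,0)$. The Koszul complex gives $H^1(\OO_S)=0$ and
$H^0(S,L)=H^0(\PP^N,\OO(1))$.

Let $D\in|L|$ be the member with $(\lambda_0,\lambda)=(1,0)$. It meets each
$\Gamma_i$ in a single point $p_i$, with multiplicity two. It is a connected
complete intersection curve, smooth off $\Gamma$ by Bertini's theorem. It is
smooth at $p_i$ because $T_{p_i}S$ is a general plane containing
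$T_{p_i}\Gamma_i$.

Choose a sufficiently ample divisor $E$ on $S$ and a general
$B\in|2E-\Gamma|$. The double cover of $S$ branched along $\Gamma+B$ has
only ordinary double points, and none of them lies over $D$. Let
$\pi:S'\to S$ be its minimal resolution, and put $L'=\pi^*L$. Since
$R\pi_*\OO_{S'}=\OO_S\oplus\OO_S(-E)$, we have $H^1(\OO_{S'})=0$ and
$|L'|=|L|$. The curve $C=\pi^{-1}(D)$ is smooth except over the $p_i$. It is
irreducible because it is simply branched over the nonempty set $B\cap D$.

Near $p_i$ choose coordinates $(w,v)$ on $S$ such that $\Gamma_i=\{v=0\}$,
the function $w$ restricts to $w_1/w_0$, and the cover is $v=y^2$. In a
suitable trivialization, the member of $|L'|$ with coordinates $(1,\lambda)$
has equation
\[
w^2+2m_iw+\ell_i+y^2U=(w+m_i)^2+(y\sqrt U)^2+\ell_i-m_i^2 .
\]
Here $U=U(w,v,\lambda)$ is a unit because $D$ is smooth. So $C$ has $\delta$
nodes, and near $C$ the ideal of $V_{L',\delta}(S')$ is generated by the
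functions $\ell_i-m_i^2$.
\end{proof}

\section{Residual curves and superabundant components}\label{sec:residual}
In this section $d\ge6$. Fix a smooth plane section $\Gamma\subset X$, put
$L=\OO_\Gamma(1)$, and let $\xi\in H^0(L)^4$ define the inclusion
$\Gamma\subset\PP^3$. Let $B$ be a line bundle on $\Gamma$ of large degree
$b$. The symbol $O(1)$ denotes a quantity bounded independently of $b$.

Let $Y=\PP(L\oplus B)$, with tautological class $H$, fibre class $F$ and
fibre coordinates $\alpha,\beta$. For a general $\eta\in H^0(B)^4$, the
vector $\eta(\gamma)$ is nonzero and lies off the tangent line to $\Gamma$
at $\gamma$, for every $\gamma\in\Gamma$. Then
\[
\nu=\alpha\xi+\beta\eta:Y\longrightarrow\PP^3
\]
is a finite morphism that embeds each ruling as a line. It maps the section
$\Gamma_0=\{\beta=0\}$ isomorphically onto $\Gamma$ and is an immersion
along $\Gamma_0$. Write
\[
\nu^*X=\Gamma_0+R,\qquad C_\eta=\nu(R),\qquad n=b+d-1 .
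\]
We have $H^2=n+1$ and
\begin{equation}\label{eq:classes}
\Gamma_0\equiv H-bF,\qquad R\equiv(d-1)H+bF,\qquad
K_Y\equiv-2H+(b+O(1))F .
\end{equation}

The proof of Theorem~\ref{thm:C} has three steps. The curves $C_\eta$ are
nodal and move in a superabundant family (Lemmas~\ref{lem:residual}
and~\ref{lem:dimension}). A normal bundle computation shows that no surface
cutting out a nearby curve has a singular curve through all of its nodes
(Lemma~\ref{lem:allnodes}). Monodromy and Mumford's theorem on zero-cycles
exclude a singular curve through only some of them (Lemma~\ref{lem:subset}).

\subsection{The family of residual curves}

\begin{lemma}\label{lem:residual}
There is a dense open set $U\subset H^0(B)^4$ with the following properties.
\begin{enumerate}
\item For $\eta\in U$, the curve $C_\eta$ is an irreducible nodal member of
$|\OO_X(n)|$ with normalization $R$. Its number of nodes $\delta$ is
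constant.
\item The variety $U_2$ of triples $(\eta,q,q')$, where $\eta\in U$ and
$q\ne q'$ are nodes of $C_\eta$, is irreducible and dominates $X\times X$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the threefold $\Omega=\{(\gamma,q)\in\Gamma\times X:q\ne\gamma\}$, the
class of $\eta(\gamma)$ modulo the span of $\gamma$ and $q$ is a section
$\sigma_\eta$ of a bundle of rank two. Its zero scheme is
$R\setminus\Gamma_0$, and on it $\nu$ is the projection to $X$. Since $b$ is
large, the value and the $\gamma$-derivative of $\sigma_\eta$ can be
prescribed independently at any four points with distinct $\gamma$. In
particular $R\setminus\Gamma_0$ is smooth for general $\eta$. The remaining
properties follow by counting conditions.

The projection fails to be an immersion at a zero of $\sigma_\eta$ exactly
when the $\gamma$-derivative also vanishes. This imposes four conditions at
a point of a threefold. Three points of $R\setminus\Gamma_0$ over the same
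$q$ impose six conditions on five parameters. Neither happens for general
$\eta$.

Two points $(\gamma_1,q)$ and $(\gamma_2,q)$ impose four conditions on four
parameters. So for general $\eta$ the double points avoid any given proper
closed subset of these parameters. We may thus assume that $q\notin\Gamma$
and that the lines $\overline{\gamma_iq}$ are transverse to $X$ at $q$. The
$q$-derivative of $\sigma_\eta$ at $(\gamma_i,q)$ is then invertible. The
tangent direction of the $i$th branch is the inverse image under it of the
$\gamma$-derivative. Equality of the two directions is a fifth condition, so
the double points are nodes.

The scheme $R\cap\Gamma_0$ is the zero scheme of the section $df_\xi(\eta)$
of $L^{d-1}\otimes B$. This section moves without base points as $\eta$
varies, so its zeros are simple. Hence $R$ is smooth at these points, and
$\nu|_R$ is an immersion there. Their images are distinct. For such an image
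$\gamma_1$ to come also from a zero $(\gamma_2,\gamma_1)$ of $\sigma_\eta$
would impose three conditions on two parameters.

Thus $R$ is smooth and maps birationally onto a nodal curve. It is connected
because its class is ample. The divisor $\nu_*Y$ has degree $n+1$ and cuts
$\Gamma+C_\eta$ on $X$, so $C_\eta\in|\OO_X(n)|$. The number
$\delta=p_a(C_\eta)-g(R)$ does not depend on $\eta$, and by
\eqref{eq:classes} it grows quadratically with $b$. This proves (i).

We claim that, for general $\eta$, distinct nodes $q,q'$ come from four
distinct rulings. If they shared two rulings, the line $\overline{qq'}$
would contain two points of $\Gamma$. It would lie in the plane of $\Gamma$,
contrary to $q\notin\Gamma$. Sharing exactly one ruling imposes six
conditions on five parameters, namely $q$ and three points of $\Gamma$,
because $q'$ is then one of finitely many points of $X$ on a given line.
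This proves the claim.

Consider the irreducible variety of tuples $(\gamma_1,\dots,\gamma_4,q,q')$,
where the $\gamma_i$ are distinct and $q\ne q'$ lie in $X\setminus\Gamma$.
The vanishing of $\sigma_\eta$ at $(\gamma_1,q)$, $(\gamma_2,q)$,
$(\gamma_3,q')$ and $(\gamma_4,q')$ consists of eight independent linear
conditions on $\eta$. They define a vector bundle over this variety. By the
claim, $U_2$ is the image of a nonempty open subset of that bundle, which
gives (ii).
\end{proof}

Put $V=V_{n,\delta}(X)$, and let $W$ be an irreducible component of $V$
containing all the curves $C_\eta$ with $\eta\in U$.

\begin{lemma}\label{lem:dimension}
For $b\gg0$, the component $W$ is superabundant.
\end{lemma}
\begin{proof}
A general ruling meets $C_\eta$ in at least $d-1$ distinct points. The curve
$C_\eta$ is irreducible and nonplanar, so its trisecant lines form a family
of dimension at most one \cite[Chapter~III, \S1]{ACGH}. Hence $C_\eta$
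determines the curve of rulings up to finitely many choices. The
parametrization of this curve by $\Gamma$ is recovered by intersecting with
the plane of $\Gamma$. In turn, the rulings determine $\eta$ up to
$\eta\mapsto c\eta+h\xi$, with $c\in\C^*$ and $h\in H^0(B\otimes L^{-1})$.
Therefore
\[
\dim W\ge4h^0(B)-h^0(B\otimes L^{-1})-1=3b+O(1).
\]

From \eqref{eq:classes} we get $R^2=(d^2-1)b+O(1)$ and
$K_Y\cdot R=-(d+1)b+O(1)$. So $2g(R)-2=(d^2-d-2)b+O(1)$. Since
$K_X\cdot C_\eta=d(d-4)n$, Riemann--Roch on $X$ gives
\[
\dim|\OO_X(n)|-\delta=\chi(\OO_X)-2+g(R)-K_X\cdot C_\eta
=\tfrac12(7d-d^2-2)\,b+O(1).
\]
For $d\ge6$ the coefficient of $b$ is at most $2$.
\end{proof}

\subsection{Singular curves through the nodes}
Let $C\in V$, and let $T'$ be a surface of degree $n$ with $T'\cap X=C$ as
schemes. At a smooth point of $C$, the surface $T'$ is smooth and transverse
to $X$. At a node, the Morse lemma with a parameter gives coordinates in
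which
\[
X=\{w=0\},\qquad T'=\{uv=c(w)\}.
\]
A singular curve of $T'$ passes through this node exactly when $c=0$. In
that case the curve is smooth and transverse to $X$ there, and $T'$ has two
smooth branches transverse to $X$.

Suppose that $T'$ is singular in codimension one, and let $D'$ be the union
of its singular curves. Since $X$ is ample, we conclude that
\begin{equation}\label{eq:cycle}
D'\cdot X=\sum_{q\in\Sigma'}q
\quad\text{for a nonempty set $\Sigma'$ of nodes of $C$.}
\end{equation}

The case where $\Sigma'$ contains every node is detected by the splitting of
a normal bundle sequence, in the manner of \cite{HH}.

\begin{lemma}\label{lem:allnodes}
Let $b\gg0$ and $\eta\in U$. If $C\in V$ is sufficiently close to $C_\eta$,
then the set $\Sigma'$ in \eqref{eq:cycle} cannot contain all the nodes of
$C$.
\end{lemma}
\begin{proof}
Let $N_C$ be the normal bundle of the immersion $\widetilde C\to\PP^3$ of
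the normalization of $C$. It has the quotient $\OO_{\widetilde C}(d)$,
pulled back from the normal bundle of $X$. If $\Sigma'$ contains every node,
the tangent planes to the branches of $T'$ split this quotient. So
$H^0(N_C(-d))\ne0$. The normalizations form a smooth family over
$V_{\mathrm{red}}$. By semicontinuity it suffices to prove
$H^0(N_{C_\eta}(-d))=0$.

The map $\nu$ is an immersion along $R$. We know this at the points of
$\Gamma_0$. At the other points, $\nu|_R$ is an immersion into $X$, and the
smoothness of $\nu^*X$ shows that $d\nu$ sends a vector transverse to $R$
outside $T_X$. We thus have an exact sequence
\[
0\longrightarrow\OO_R(R-dH)\longrightarrow N_{C_\eta}(-d)
\longrightarrow\OO_R(K_Y+(4-d)H)\longrightarrow0 .
\]
The first term has degree $-\Gamma_0\cdot R=-b-d(d-1)$. The last has degree
$-(d+1)b-d(d-4)b+O(1)$. Both degrees are negative, so the middle term has no
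sections.
\end{proof}

For $m\ge1$, let $\Xi_m\subset X^m$ be the Zariski closure of the set of
tuples whose sum equals $D'\cdot X$ for some effective one-cycle $D'$ on
$\PP^3$ meeting $X$ properly. That set is constructible, since $D'$ ranges
over a Chow variety. All these sums are rationally equivalent on $X$,
because $D'$ is rationally equivalent to $m/d$ times a line. Rational
equivalence is preserved by specialization, so the same holds for all the
tuples in $\Xi_m$.

The nodes of the curves $C_\eta$ form a finite \'etale cover of $U$. Let
$U'\to U$ be its Galois closure, with group $\mathfrak G$. Over the
connected variety $U'$, the nodes are given by a set $\Sigma$ of $\delta$
morphisms $q:U'\to X$, which $\mathfrak G$ permutes.

\begin{lemma}\label{lem:subset}
Let $\Sigma'\subset\Sigma$ have $m$ elements, where $0<m<\delta$. Then the
morphism $(q)_{q\in\Sigma'}:U'\to X^m$ does not take values in $\Xi_m$.
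\end{lemma}
\begin{proof}
Fix a nonzero $\omega\in H^0(X,\omega_X)$, and consider the
$\mathfrak G$-invariant subspace
\[
K=\Bigl\{(c_q)\in\C^\Sigma:\ \sum_{q\in\Sigma}c_q\,q^*\omega=0
\text{ on }U'\Bigr\}.
\]
By Mumford's theorem \cite{Mumford}, the two-form induced by $\omega$
vanishes on every smooth variety parametrizing mutually rationally
equivalent effective zero-cycles. If the lemma failed, $K$ would contain the
indicator vector of $\Sigma'$, which is not constant.

By Lemma~\ref{lem:residual}(ii), the group $\mathfrak G$ is doubly
transitive on $\Sigma$. So $\C^\Sigma$ is the direct sum of the trivial
representation and one nontrivial irreducible representation. Hence $K$
would contain every vector whose coordinates add up to zero. This gives
$q^*\omega=q'^*\omega$ for $q\ne q'$. But $(q,q'):U'\to X\times X$ is
dominant, and the two pullbacks of $\omega$ to $X\times X$ are different.
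\end{proof}

These two lemmas exclude every possibility for the set $\Sigma'$ in
\eqref{eq:cycle}.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Given a large $n$, take $b=n-d+1$. The component $W$ is superabundant by
Lemma~\ref{lem:dimension}. By Lemma~\ref{lem:subset}, we can choose
$\eta\in U$ so that no proper nonempty set of nodes of $C_\eta$ gives a
point of the corresponding $\Xi_m$. The sets $\Xi_m$ are closed and the
nodes vary continuously. So the same is true for every curve in an analytic
neighbourhood of $C_\eta$ in $V$.

Shrink this neighbourhood so that Lemma~\ref{lem:allnodes} applies. By
\eqref{eq:cycle}, none of its curves is cut on $X$ by a surface singular in
codimension one. The members of $W$ that are cut by such a surface form a
constructible set. This set misses a nonempty analytic open subset of the
irreducible variety $W$, so it lies in a proper Zariski closed subset of
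$W$.
\end{proof}

\end{document}
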